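# A Brownian encoding of invasion percolation in high dimensions. Applications to the ponds and to the percolation probability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Invasion percolation grows a subset of $\mathbb Z^d$ by always crossing the lightest edge on its boundary. For $d>6$, the accepted weights and the sizes of the ponds are expected to have mean-field limit laws. We prove this for the nearest-neighbour lattice with $d\ge 11$, and for sufficiently spread-out lattices with $d>6$.

Following Broutin and Marckert [*Probab. Theory Related Fields*, vol. 166, 2016], we use the Prim order to encode the clusters met at all levels in a single real-valued walk. We show that this walk converges to a Brownian motion, and that the ponds converge to the faces of its convex minorant. We also prove that the percolation probability has a right derivative at the critical point, and express it in terms of subcritical quantities.

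## 1 Introduction

Give the edges of an infinite graph i.i.d. continuous weights, start from one vertex, and repeatedly add the far end of the lightest edge leaving the current set. This is Prim's algorithm, known in physics as *invasion percolation* [29]. The rule has no parameter, yet on $\mathbb Z^d$ the upper limit of the accepted weights is the percolation threshold [11, 18]. An accepted edge that is heavier than all later ones is an *outlet*, and the outlets cut the invaded set into finite *ponds*. Outlet weights and pond sizes measure how the process approaches criticality.

These quantities are well understood on trees [1, 4, 15, 28], and much is known in the plane [12, 14]. Showing that high-dimensional lattices behave like trees is an open problem; see [4] and [22, Section 16.1]. There are two difficulties: the invaded set is not a percolation cluster, and it keeps using slightly supercritical edges.

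Critical and subcritical clusters are now described very precisely [7, 8, 9, 21]. Above the threshold, the percolation probability is known up to constants [5], and Gu, Hutchcroft and Li [17] have recently obtained diffusivity and metric exponents. We know of no limit law for outlets or ponds in any dimension $d\ge3$, and of no asymptotic equivalent for the percolation probability there. In this paper we obtain both in high dimensions.

**Prim's order and a single walk.** Broutin and Marckert [10] observed that, once vertices are listed in the order of Prim's algorithm, the percolation clusters are intervals at all levels simultaneously. On complete graphs and Cayley trees, they used this to encode the whole coalescent by one path, the level acting as a drift as in Bertoin [6]. Their proofs rely on exact symmetries, which the lattice lacks.

We use their idea to cross the critical point. We define a walk whose running minimum, after adding a drift, records the clusters at the corresponding level. A continuous path is determined by its running minima under large *negative* drifts. It therefore suffices to study one subcritical level at a time, and the supercritical levels follow.

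**Ponds and outlets.** The walk converges to a Brownian motion (Theorem 2). Consequently, the outlet weights and pond sizes converge to an explicit Poisson process (Theorem 3).

**The percolation probability.** We prove that $\theta(p)\sim A(p-p_c)$ as $p\downarrow p_c$. We also show that finite clusters have the same scaling function on both sides of $p_c$ (Theorem 4).

## 2 Main results about invasion and near-critical percolation

Fix $d>6$ and $\varrho\ge1$. Let $\mathbb G$ be the graph on $\mathbb Z^d$ in which $x\sim y$ when $0<\|x-y\|_1\le\varrho$, and let $\Delta$ be its degree. The weights $(w_e)$ are i.i.d. exponential with mean one. An edge is *$t$-open* if $w_e\le t$, which gives bond percolation with $p=1-e^{-t}$.

Write $t_c$ for the critical level, $\mathcal C_v(t)$ for the cluster of $v$, and $\mathcal C=\mathcal C_0$. Set $T_t(x,y)=\mathbb P(y\in\mathcal C_x(t))$ and $\theta(t)=\mathbb P(|\mathcal C(t)|=\infty)$. Throughout, we assume that
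$$T_{t_c}(x,y)\asymp(1+|x-y|)^{2-d}.\tag{1}$$
This is a theorem when $\varrho=1$ and $d\ge11$ [13, 19], and when $d>6$ and $\varrho$ is large [20].

Let $u_1=0,u_2,\dots$ be the invaded vertices in the *Prim order*, and let $V_k=\{u_1,\dots,u_k\}$. Let $\omega_k$ be the weight of the lightest edge leaving $V_k$; its far end is $u_{k+1}$. Define
$$Y(k)=\sum_{j=1}^k\Big(t_c-\max_{j\le i\le k}\omega_i\Big),\qquad k\ge0.$$
Call $k$ a *$t$-cut* if $\omega_k>t$. Part (a) of the next lemma is the observation of [10, Section 4.1].

**Lemma 1.** *For every $t\ge0$:*

*(a) The $t$-cuts split $(u_k)$ into intervals. Each finite interval is a $t$-cluster, and an infinite one is contained in a $t$-cluster.*

*(b) The $t$-cuts are the times at which $Y(k)+(t-t_c)k$ reaches a strict new minimum.*

Our results involve two constants $\kappa,\sigma\in(0,\infty)$. They are characterised by the following asymptotics as $\varepsilon\downarrow0$, which we prove in Section 6 (see [7, 9] for results of this kind):
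$$\mathbb E|\mathcal C(t_c-\varepsilon)|\sim\frac1{\kappa\varepsilon},\qquad \mathbb E|\mathcal C(t_c-\varepsilon)|^2\sim\frac{\sigma^2}{\kappa\varepsilon^3}.\tag{2}$$
Let $\mathsf B$ be a standard Brownian motion.

**Theorem 2.** *As $N\to\infty$, $(N^{-1/2}Y(\lfloor Nz\rfloor))_{z\ge0}$ converges in distribution to $\sigma\mathsf B$, for the topology of uniform convergence on compact sets.*

Let $W_k=\sup_{j\ge k}\omega_j$. The outlets are the steps $o_1<o_2<\cdots$ at which $\omega_k=W_k$. With $o_0=0$, the $i$th pond has size $o_i-o_{i-1}$. Let $-\mathsf W(z)$ be the slope at $z$ of the greatest convex minorant of $\mathsf B$ on $[0,\infty)$.

**Theorem 3.** *The finite-dimensional distributions of $(\sqrt N(W_{\lceil Nz\rceil}-t_c))_{z>0}$ converge to those of $\sigma\mathsf W$. Moreover, the points*
$$\Big(\frac{\sqrt N(\omega_{o_i}-t_c)}{\sigma},\ \frac{o_i-o_{i-1}}N\Big),\qquad i\ge1,$$
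*converge in distribution, for the vague topology on $(0,\infty)^2$, to a Poisson process with intensity $(2\pi z)^{-1/2}e^{-\lambda^2z/2}\,d\lambda\,dz$.*

In the limit, the outlet heights thus have intensity $d\lambda/\lambda$. A pond of height $\lambda$ has size $\mathcal N^2/\lambda^2$, with $\mathcal N$ standard normal.

**Theorem 4.** *As $\varepsilon\downarrow0$, we have $\theta(t_c+\varepsilon)\sim2\varepsilon/(\kappa\sigma^2)$. Moreover, for every $\lambda\in\mathbb R$,*
$$\sqrt n\;\mathbb P\big(n\le|\mathcal C(t_c+\lambda/\sqrt n)|<\infty\big)\longrightarrow\frac1{\kappa\sigma}\int_1^\infty\frac{e^{-\lambda^2z/2\sigma^2}}{\sqrt{2\pi z^3}}\,dz.$$

**Note 5.** These results concern weights and volumes. We do not obtain the scaling limit of the invaded set as a subset of $\mathbb R^d$. Also, Theorem 3 does not count the ponds of size $o(N)$.

Section 4 introduces a martingale attached to the Prim order, and Section 5 uses it to bound the accepted weights. Section 6 proves a law of large numbers that identifies its compensator. The theorems are proved in Sections 7 and 8.

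## 3 Notation and classical estimates

The constants $c,C$ may change from line to line. Let $J$ be the adjacency matrix of $\mathbb G$, and let $G$ be the Green function of simple random walk on $\mathbb Z^d$. Products are matrix products, so $G^j(x,y)\asymp(1+|x-y|)^{2j-d}$ for $j=1,2,3$. For a finite set $A$, put
$$\mathrm{En}(A)=\langle1_A,G1_A\rangle,\qquad\Gamma(A)=\max_vG^21_A(v).$$
Let $\mathrm{En}_R(A)$ be the part of $\mathrm{En}(A)$ due to pairs at distance greater than $R$. Let $\partial A$ be the set of edges leaving $A$, and $e^+$ the outer end of $e\in\partial A$.

We omit the level when it is clear. Let $\mathcal C^A_v$ be the cluster of $v$ in $\mathbb G\setminus A$, which is empty if $v\in A$. Let $T^A$ be the corresponding two-point function. For $h>0$, set
$$\chi^A(v)=\mathbb E|\mathcal C_v^A|,\qquad m^A(v)=\mathbb E\big[1-e^{-h|\mathcal C^A_v|}\big],$$
and write $\chi$ and $m$ when $A=\varnothing$.

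We use four known consequences of (1).

- **(K1)** For $t<t_c$, $\chi(t)\asymp(t_c-t)^{-1}$, and $|\mathcal C(t)|$ has exponential tails [3].
- **(K2)** $\mathbb P(|\mathcal C(t)|\ge n)\le C(n^{-1/2}+(t-t_c)_+)$; see [5] and [23, Lemma 2.1].
- **(K3)** In any subgraph of $\mathbb G$, the probability that the $t_c$-cluster of $v$ contains a vertex at intrinsic distance $n$ from $v$ is at most $C/n$ [26].
- **(K4)** The probability that some $t_c$-cluster has more than $\lambda r^4$ vertices in $[-r,r]^d$ is at most $Cr^de^{-c\lambda}$; see [2] and [27, Section 4].

For $t<t_c$, the BK inequality and the tree-graph bounds of [3] give
$$\mathbb E\big[|\mathcal C_x|;\,y\in\mathcal C_x\big]\le\chi T^2(x,y),\qquad0\le\chi^A(v)-\chi^{A\cup B}(v)\le\chi\,T1_B(v).\tag{3}$$
If we keep the constraint that the branch leading to $v$ avoids $A$, they also give
$$\mathbb E|\mathcal C^A_v|^2\le\chi^A(v)\chi^2,\qquad\mathbb E|\mathcal C^A_v|^3\le3\chi^A(v)\chi^4,\tag{4}$$
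$$\mathbb E\,\mathrm{En}(\mathcal C^A_v)\le C\chi^A(v),\qquad\mathbb E\,\mathrm{En}_R(\mathcal C^A_v)\le CR^{6-d}\chi^A(v),\qquad\mathbb E\langle1_{\mathcal C^A_v},G1_A\rangle\le C\,\Gamma(A).\tag{5}$$

Two set functions measure how much can be reached from the boundary of $A$:
$$\mathcal E(A)=\sum_{e\in\partial A}\chi^A(e^+),\qquad\Xi(A)=\sum_{e\in\partial A}m^A(e^+).$$
By (3), there is a constant $C_0$, independent of $t<t_c$ and $h$, such that $f=\mathcal E/\chi$ and $f=\Xi/(h\chi)$ both satisfy
$$0\le f(A)\le\Delta|A|,\qquad0\le f(A)+f(B)-f(A\cup B)\le C_0\langle1_A,G1_B\rangle\tag{6}$$
for all disjoint finite sets $A,B$.

## 4 Prim's order and the exploration of subcritical clusters

### 4.1 The linear representation

Let $g_y(k)$ be the last $y$-cut in $\{1,\dots,k\}$, or $0$ if there is none. This is the number of $j\le k$ with $\max_{j\le i\le k}\omega_i>y$. Hence
$$Y(k)+(t-t_c)k=R^t(k)-I^t(k),\qquad R^t(k)=\int_0^t(k-g_y(k))\,dy,\qquad I^t(k)=\int_t^\infty g_y(k)\,dy.\tag{7}$$

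*Proof of Lemma 1.* (a) If $k=0$ or $k$ is a $t$-cut, no $t$-open edge leaves $V_k$. After reaching $u_{k+1}$, the algorithm takes $t$-open edges as long as one is available. So it stays in the cluster of $u_{k+1}$, and the next cut occurs when that cluster is exhausted.

(b) At a $t$-cut, $R^t$ vanishes and $I^t$ increases strictly. At any other step, $I^t$ is unchanged and $R^t\ge0$. Thus $-I^t$ is the running minimum in (7). ∎

### 4.2 A martingale

Fix $s<t_c$ and $h>0$, and take $\chi,m,\Xi$ at level $s$. By Lemma 1, the invasion visits complete $s$-clusters $B_0,B_1,\dots$ one after the other. Put $A_i=B_0\cup\dots\cup B_i$, $k_i=|A_i|$ and $y_i=\omega_{k_i}$. Let $e_i\in\partial A_i$ be the edge of weight $y_i$.

Let $\mathcal F_i$ be generated by $B_0,\dots,B_i$ and $(e_j,y_j)_{j<i}$. For $e\in\partial A_i$, let $b_i(e)$ be the maximum of $s$ and of those $y_j$, $j<i$, for which $e\in\partial A_j$.

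The history constrains an edge $e\in\partial A_i$ only by $w_e>b_i(e)$, and it does not constrain edges with both ends outside $A_i$. So, given $\mathcal F_i$, the variables $w_e-b_i(e)$ are i.i.d. exponential. Given $(e_i,y_i)$ as well, $B_{i+1}$ has the law of $\mathcal C^{A_i}_{e_i^+}(s)$. With $\Lambda_{-1}=0$, define
$$X_i=\sum_{e\in\partial A_i}(y_i-b_i(e))_+,\qquad\Lambda_i=\sum_{j\le i}\sum_{e\in\partial A_j}m^{A_j}(e^+)\,(y_j-b_j(e))_+,\qquad Z_i=e^{\Lambda_{i-1}-hk_i}.$$
Note that $0\le\Lambda_i-\Lambda_{i-1}\le mX_i$.

**Lemma 6.** *(a) Given $\mathcal F_i$, the variable $X_i$ is exponential with mean one. The process $(Z_i)$ is an $(\mathcal F_i)$-martingale.*

*(b) We have $\sum_{j\le i}X_j\le\Delta I^s(k_i)$. Writing $V^y=V_{g_y(k_i)}$, we also have*
$$\int_s^\infty\Xi(V^y)\,dy\ \le\ \Lambda_i\ \le\ \int_s^\infty\sum_{j:\,B_j\subset V^y}\Xi(B_j)\,dy.\tag{8}$$

*Proof.* (a) The conditional density of $(e_i,y_i)$ at $(e,y)$ is
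$$\mathbf 1_{\{y>b_i(e)\}}\exp\Big(-\sum_{e'\in\partial A_i}(y-b_i(e'))_+\Big).$$
This gives the law of $X_i$. With $H(y)=\sum_e(1-m^{A_i}(e^+))(y-b_i(e))_+$, it also gives $\mathbb E[Z_{i+1}/Z_i\mid\mathcal F_i]=\int_0^\infty H'e^{-H}=1$.

(b) Write $(y_j-b_j(e))_+=\int_s^\infty\mathbf 1_{\{b_j(e)\le y<y_j\}}\,dy$. For given $e$ and $y$, at most one $j\le i$ contributes, namely the first with $e\in\partial A_j$ and $y_j>y$. Such a $j$ exists for every $e\in\partial V^y$. Whenever it exists, $A_j$ is contained in $V^y$ and contains the $s$-cluster of the inner end of $e$.

Since $m^A$ decreases with $A$, (8) follows. At most $\Delta|V^y|$ edges contribute at level $y$, which gives the first claim. ∎

We often stop the exploration as follows. For $k\ge1$ and $t\in(s,\infty]$, let
$$\nu=\min\{i:\ k_i\ge k\ \text{ or }\ y_i>t\},\qquad n_t=\mathbb E\big[|\mathcal C(t)|\wedge k\big],\qquad n_\infty=k.$$
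We have $\nu\le k$, and the event $\{j\le\nu\}$ is decided before $B_j$ is revealed. Bounds such as (4) and (5) may therefore be summed over $j\le\nu$, as in Wald's identity. In expectation, the terms $\chi^A(v)$ add up to $\mathbb Ek_\nu$, and the terms $\Gamma(A)$ add up to at most $\mathbb E[\nu\Gamma(V_k)]$.

**Lemma 7.** *We have*
$$\mathbb Ek_\nu\le(2+\chi^2/k)\,n_t,\qquad\mathbb E\nu\le\Delta\min\{(t-s)n_t,\ \mathbb EI^s(k)\},$$
$$\mathbb E\,\mathrm{En}(A_\nu)\le C\,\mathbb Ek_\nu+C\,\mathbb E[\nu\Gamma(V_k)].$$

*Proof.* We have $k_\nu\le|\mathcal C(t)|\wedge k+|B_\nu|\mathbf 1_{\{|\mathcal C(t)|\ge k\}}$. Summing (4) gives $\mathbb E|B_\nu|^2\le\chi^2\mathbb Ek_\nu$. By Cauchy–Schwarz, $\mathbb Ek_\nu\le n_t+\chi(n_t\,\mathbb Ek_\nu/k)^{1/2}$, which yields the first bound.

By Lemma 6(a), $\mathbb P(y_i\le t\mid\mathcal F_i)$ is the conditional mean of $\sum_e(y_i\wedge t-b_i(e))_+$. Sum over the $i\le\nu$ with $k_i<k$. At most $\Delta(|\mathcal C(t)|\wedge k)$ edges appear, and each contributes at most $t-s$ in total. The sum is also at most $\Delta I^s(k)$, by Lemma 6(b). This gives the second bound.

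The third bound follows by summing (5). ∎

## 5 Bounding the accepted weights

The aim of this section is the following proposition.

**Proposition 8.** *(a) For all $k\ge1$, we have $\mathbb E\sqrt{W_k-t_c}\le Ck^{-1/4}$ and $\mathbb E\sqrt{I^{t_c}(k)}\le Ck^{1/4}$.*

*(b) For small $\varepsilon>0$ and all $z\ge1$, we have $\mathbb P(z\varepsilon^{-2}\le|\mathcal C(t_c+\varepsilon)|<\infty)\le C\varepsilon z^{-1/20}$.*

Here $W_k>t_c$, because critical clusters are finite. Put
$$M_k=\max_{k\le j\le2k}(\omega_j-t_c)_+,\qquad U_k=\mathrm{En}(V_k)/k.$$
Deterministically, $1\le U_k\le Ck^{2/d}$, and
$$W_k-t_c\le\sum_{l\ge0}M_{2^lk},\qquad I^{t_c}(k)\le\sum_{l:\,2^l\le k}2^{l+1}M_{2^l}.\tag{9}$$

### 5.1 Heavy edges and capacity

If the invasion accepts a heavy edge while the invaded set has large capacity, then $\Lambda$ is large, and the martingale makes this unlikely. For related uses of capacity and of the two-point matrix in supercritical percolation, see [23, 24].

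**Lemma 9.** *There are random variables $Q_k\ge0$ with $\mathbb P(Q_k\ge x)\le Ce^{-x}$ such that*
$$M_k\le CU_kQ_k/\sqrt k.$$
*Moreover, $\mathbb E[Q_k;\,|\mathcal C(t_c+\varepsilon)|\ge\varepsilon^{-2}]\le C\varepsilon$ when $\varepsilon$ is small and $k\ge\varepsilon^{-2}$.*

*Proof.* For bounded $k$, take $Q_k=M_k$. For large $k$, choose $s$ with $\chi(s)=\sqrt k$, take $h=1/k$, and let $Q_k=\max\{\Lambda_i:k_i\le2k\}$, with $\max\varnothing=0$.

Let $i$ be the first index with $k_i\le2k$ and $\Lambda_i\ge x$. Averaging over $B_{i+1}$ shows that $Z_{i+1}$ has conditional mean at least $(1-m)e^{x-2}$. Since $\mathbb EZ_0=1-m$, optional stopping gives $\mathbb P(Q_k\ge x)\le e^{2-x}$.

For the last claim, let $\iota$ be the first index with $k_\iota\ge\varepsilon^{-2}$. The event in question is $\{y_j\le t_c+\varepsilon\text{ for all }j<\iota\}$. It belongs to $\mathcal F_\iota$, and has probability at most $C\varepsilon$ by (K2). We have $m\le k^{-1/2}\le\varepsilon$ and $t_c-s\le C\varepsilon$, so on this event
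$$\Lambda_{\iota-1}\le m\Delta(t_c+\varepsilon-s)\varepsilon^{-2}\le C.$$
It remains to apply the same stopping argument conditionally on $\mathcal F_\iota$.

We now bound $M_k$. For $x\in A$, split an open path from $x$ at its last visit to $A$. The BK inequality gives
$$\chi\le\sum_{a\in A}T(x,a)\Big(1+\sum_{v\sim a}\chi^A(v)\Big).$$
Integrate this against the equilibrium measure of $A$, which has mass $\mathrm{Cap}(A)$ and $G$-potential at most one. We obtain $\chi\,\mathrm{Cap}(A)\le C(|A|+\mathcal E(A))$.

Let $k\le j\le2k$. The variational formula for the capacity gives $\mathrm{Cap}(V_j)\ge k^2/\mathrm{En}(V_k)=k/U_k$. By (4), $\Xi\ge h\mathcal E/2$. Since $U_k=o(\sqrt k)$, it follows that $\Xi(V_j)\ge c\sqrt k/U_k$. If $\omega_j>t_c$, then $j=k_i$ for some $i$, and (8) gives $Q_k\ge(\omega_j-t_c)\,\Xi(V_j)$. ∎

### 5.2 The invaded set is sparse

**Lemma 10.** *Let $\mathcal I_\varepsilon$ be the set of vertices whose $(t_c+\varepsilon)$-cluster is infinite. For $0<\varepsilon\le1$ and integers $r,j\ge1$,*
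$$\mathbb E\big|\mathcal I_\varepsilon\cap[-r,r]^d\big|^j\le C_j(\varepsilon r^d+r^{9/2})^j.$$

*Proof.* Let $n=\lceil1/\varepsilon\rceil$. Call $x$ *deep* if $\mathcal C_x(t_c)$ contains a geodesic of length $n$ starting at $x$.

Condition on the configuration at level $t_c+\varepsilon$. Given $j$ vertices of $\mathcal I_\varepsilon$, choose a geodesic of length $n$ from each. With conditional probability at least $e^{-Cj}$, all their edges are $t_c$-open, and they then remain geodesics at level $t_c$. It thus suffices to bound the $j$th moment of the number of deep vertices in the box.

By (K3) and successive conditioning, $l$ given vertices are deep and in distinct clusters with probability at most $(C\varepsilon)^l$. By (K4), outside an event of probability $Cr^de^{-c\sqrt r}$, no cluster has more than $r^{9/2}$ vertices in the box. Grouping the $j$ vertices by cluster bounds the moment by $C_j+C_j\sum_{l\le j}(\varepsilon r^d)^lr^{9(j-l)/2}$. ∎

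Write $F_k\prec a_k$ if, for every $\eta>0$, the probability $\mathbb P(F_k>k^\eta a_k)$ decays faster than any power of $k$.

**Lemma 11.** *We have $U_k\prec1$ and $\Gamma(V_k)\prec k^{5/14}$.*

*Proof.* Suppose that $U_k\prec k^{1/2-\beta}$ for some $\beta\in(0,1/2]$. This holds initially with $\beta=1/2-2/d$. Lemma 9 and (9) give $W_k-t_c\prec k^{-\beta}$.

By Lemma 1, the block $D=V_{2k}\setminus V_k$ lies in $\mathcal I_\varepsilon$ as soon as $W_k\le t_c+\varepsilon$. It also lies within distance $Ck$ of the origin. Lemma 10 and a union bound over polynomially many boxes give, simultaneously for all $v$ and $r$,
$$|D\cap(v+[-r,r]^d)|\prec\min\{k,\ k^{-\beta}r^d+r^{9/2}\}.$$
Sum over dyadic $r$ against $r^{2-d}$, and then against $r^{4-d}$. Since $d\ge7$,
$$\max G1_D\prec1+k^{2(1+\beta)/d-\beta},\qquad\Gamma(D)\prec k^{1/3}+k^{4(1+\beta)/d-\beta}.$$
The same bounds hold for $V_k$: add up dyadic blocks, and bound the contribution of the first $k^\eta$ vertices trivially.

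The first bound allows us to replace $\beta$ by $\min\{1/2,\ \beta+1/2-3/d\}$. As $d>6$, we reach $\beta=1/2$ after finitely many steps. The second bound then gives the claim, since $6/d-1/2\le5/14$. ∎

Lemmas 9 and 11 and (9) give $\mathbb EI^{t_c}(k)\le Ck^{11/20}$. Hence, in the setting of Lemma 7,
$$\mathbb E[\nu\Gamma(V_k)]\le k^{2/5}\,\mathbb E\nu+C,\qquad\mathbb E\nu\le Ck^{11/20}+\Delta(t_c-s)k.\tag{10}$$

*Proof of Proposition 8.* Choose $s$ with $\chi(s)=\sqrt k$.

(a) Lemma 7 with $t=\infty$, together with (10), gives $\mathbb EU_k\le C$. By Lemma 9 and Cauchy–Schwarz, $\mathbb E\sqrt{M_k}\le Ck^{-1/4}$. Now use (9) and the subadditivity of the square root.

(b) Let $t=t_c+\varepsilon$ and $k=z\varepsilon^{-2}$. By (K2), $n_t\le C\varepsilon k$, so $\mathbb E\nu\le C\varepsilon^2k$. Lemma 7 and (10) give
$$\mathbb E[U_k;\,|\mathcal C(t)|\ge k]\le C\varepsilon(1+\varepsilon k^{2/5})\le C\varepsilon z^{2/5}.$$
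If $k\le|\mathcal C(t)|\le2k$, then $M_k\ge\varepsilon$, and so $\sqrt{U_kQ_k}\ge cz^{1/4}$. By Cauchy–Schwarz and the last claim of Lemma 9, this event has probability at most $C\varepsilon z^{1/5-1/4}$. Sum over dyadic multiples of $z$. ∎

## 6 A law of large numbers inside subcritical clusters

We now show that $\Xi(B)$ is close to $\kappa m|B|$ for the clusters met by the invasion. Blanc-Renaudie and Nachmias [9] prove a related statement for the number of edges between two clusters on the torus, by improving an estimate over successive subcritical levels. We also let the level grow. Our argument uses a variance that decreases under coalescence, and it allows an arbitrary set to be removed.

### 6.1 Growth of the susceptibility

Let $t<t_c$. We write $\overline\sum$ for the mean sum per site of a translation-invariant function over ordered tuples of distinct clusters. Precisely, one cluster of the tuple is required to contain $0$, the summand is divided by its size, and the expectation is taken. By translation invariance, it does not matter which cluster is chosen.

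Let $e(A,B)$ be the number of edges between $A$ and $B$. Two clusters merge at rate $e(A,B)$, and the exponential tails in (K1) justify the differentiations below. Define a probability law $\pi$ and a function $\xi$ with values in $[0,\Delta]$ by
$$\pi(F)=\frac1\chi\,\overline{\sum_A}|A|^2F(A)=\frac{\mathbb E[|\mathcal C|F(\mathcal C)]}\chi,\qquad\xi(A)=\frac{\mathcal E(A)}{\chi|A|}.$$

**Lemma 12.** *The ratio $\chi'/\chi^2$ has a limit $\kappa\in(0,\Delta]$ as $t\uparrow t_c$. Moreover, $\int_0^{t_c}\chi\operatorname{Var}_\pi(\xi)\,dt<\infty$.*

*Proof.* We have $\chi'=\overline\sum_{A,B}e(A,B)|A||B|=\chi^2\pi(\xi)$, and
$$\chi''=2\overline{\sum_{A,B,B'}}e(A,B)e(A,B')|B||B'|-\overline{\sum_{A,B}}e(A,B)^2|A||B|.$$
Put $\square=(T^4J^2)(0,0)$. Splitting the sum at distance $\sqrt\chi$ gives
$$\square\le C\sum_xT(0,x)(1+|x|)^{6-d}\le C\sqrt\chi.$$

By (3), the second sum in $\chi''$ is at most $\chi^2\square$. For the first sum, condition on $A$ and then on $B$. By (3),
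$$\mathbb E\big[|\mathcal C^A_v||\mathcal C^A_{v'}|;\ \mathcal C^A_v\ne\mathcal C^A_{v'}\big]\ge\chi^A(v)\chi^A(v')-\chi^2T^3(v,v').$$
So the first sum is at least $\overline\sum_A\mathcal E(A)^2-\chi^2\square=\chi^3\pi(\xi^2)-\chi^2\square$. Therefore
$$(\chi'/\chi^2)'\ge2\chi\operatorname{Var}_\pi(\xi)-C\sqrt\chi.$$
Since $0\le\chi'/\chi^2\le\Delta$ and $\sqrt\chi$ is integrable, the limit exists and the integral is finite. Integrating $-(1/\chi)'\to\kappa$ gives the first half of (2), and $\kappa>0$ by (K1). ∎

### 6.2 Almost additive set functions

Let $\mathfrak F$ be the class of translation-invariant set functions that satisfy (6).

**Proposition 13.** *There are numbers $(\bar f)_{f\in\mathfrak F}$ with the following property. For every $\eta>0$ there is $C_\eta$ such that, for all $f\in\mathfrak F$, $t<t_c$, finite $A$ and vertices $v$,*
$$\mathbb E\,\big|f(\mathcal C^A_v)-\bar f\,|\mathcal C^A_v|\big|\le\eta\,\chi^A(v)+C_\eta(1+\Gamma(A)).\tag{11}$$

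*Proof.* Let $\alpha(A)=f(A)/|A|$ and
$$\mathcal D=\chi^{-2}\,\overline{\sum_{A,B}}e(A,B)|A||B|\,(\alpha(A)-\alpha(B))^2.$$

*Step 1: $\mathcal D$ is small at some level.* By subadditivity,
$$\frac d{dt}\overline{\sum_A}f(A)^2\le\overline{\sum_{A,B}}e(A,B)f(A)f(B)=\chi^2\big(\pi(\xi\alpha^2)-\mathcal D/2\big).$$
Hence $\frac d{dt}\pi(\alpha^2)\le\chi\,(\operatorname{Cov}_\pi(\xi,\alpha^2)-\mathcal D/2)$. Since $\alpha$ is bounded, Lemma 12 and Cauchy–Schwarz give
$$\int_{s_1}^{s_2}\chi\mathcal D\,dt\le C+C\Big(\int_{s_1}^{s_2}\chi\,dt\Big)^{1/2}.$$
The last integral diverges as $s_2\uparrow t_c$. So, for fixed $s_1$, $\min_{[s_1,s_2]}\mathcal D\to0$ as $s_2\uparrow t_c$, uniformly in $f$.

*Step 2: $\mathcal D$ controls the variance of $\alpha$.* We use a local modification in the spirit of [3]. Let $t\ge t_c/2$, and set
$$\psi_A(B)=|B|(\alpha(B)-\alpha(A))^2,\qquad\Psi_A(v)=\mathbb E\,\psi_A(\mathcal C^A_v),$$
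with $\psi_A(\varnothing)=0$. The function $\psi_A(B)$ is Lipschitz in $(|B|,f(B))$. By (6), for $B\subset B'$ and $R\ge1$,
$$|\psi_A(B')-\psi_A(B)|\le C|B'\setminus B|+C\langle1_B,G1_{B'\setminus B}\rangle\le CR^2|B'\setminus B|+C\,\mathrm{En}_R(B').\tag{12}$$

Let $v\sim v'$ lie outside $A$, and put $B=\mathcal C_{v'}^{A\cup\{v\}}$. The cluster $\mathcal C^A_{v'}$ equals either $\mathcal C^A_v$ or $B$, so $\Psi_A(v')\le\Psi_A(v)+\mathbb E\psi_A(B)$. Independently of $B$, and with probability at least $c$, the only open edge at $v$ is $vv'$. So $\Psi_A(v)\ge c\,\mathbb E\psi_A(B\cup\{v\})$. Since $\mathbb E\,G1_B(v)\le C$, the first inequality in (12) yields
$$\Psi_A(v')\le C\Psi_A(v)+C.$$

Fix a vertex $x$ and a path from $x$ to $0$. With $A=\mathcal C$, iterate this inequality along the path until just before it meets $A$. Multiplying by $|\mathcal C|$ and averaging gives
$$\mathbb E\big[|\mathcal C|\Psi_{\mathcal C}(x)\big]\le C_x(\chi^2\mathcal D+\chi).$$
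Now replace $\mathcal C^A_x$, in the definition of $\Psi_A(x)$, by the unrestricted cluster $\mathcal C_x$. The left side becomes $2\chi^2\operatorname{Var}_\pi(\alpha)$. By (12), (3) and (5), the replacement changes it by at most $C\chi^2(R^2T^3(0,x)+R^{6-d})$. Choosing $R$ large and then $x$ far away, we obtain for every $\eta>0$
$$\operatorname{Var}_\pi(\alpha)\le\eta+C_\eta(\mathcal D+1/\chi).$$

*Step 3: passing to higher levels.* Fix $\eta$, choose $R$ with $R^{6-d}\le\eta$, and take $s_1$ close enough to $t_c$ that $R^2(t_c-s_1)\le\eta$. After increasing $s_1$ if necessary, Steps 1 and 2 give an $s_2<t_c$ with the following property. For every $f\in\mathfrak F$, there are $s\in[s_1,s_2]$ and $\gamma\in[0,\Delta]$ such that $D(S)=|f(S)-\gamma|S||$ satisfies
$$\mathbb E\,D(\mathcal C(s))\le\eta\chi(s).$$

For $t\le s_2$, (11) is trivial. For $t>s_2$, split $\mathcal C^A_v(t)$ into $s$-clusters $S$ of $\mathbb G\setminus A$. By (6),
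$$D(\mathcal C^A_v(t))\le\sum_SD(S)+C_0\sum_{S\ne S'}\langle1_S,G1_{S'}\rangle.$$

Consider the second sum. Pairs at distance greater than $R$ contribute at most $C\eta\chi^A(v)$ in mean, by (5). For the other pairs $x,x'$, apply the tree-graph bound to $v,x,x'$. One of the branches leading to $x$ and $x'$ contains an edge with weight in $(s,t]$. These pairs therefore contribute at most
$$C(t-s)\chi^A(v)\sum_{|x|\le R}G(0,x)(T^3J)(0,x)\le C\eta\chi^A(v).$$

In the first sum, we distinguish three kinds of clusters.

- The cluster containing $v$ contributes at most $\Delta\chi(s)$ in mean.
- The clusters adjacent to $A$ have mean total size at most $\chi(s)\,T^2J1_A(v)\le C\chi(s)\Gamma(A)$. This is the tree-graph bound with one $s$-open branch.
- Any other set $S$ is an $s$-cluster of $\mathbb G\setminus A$ with the same probability as in $\mathbb G$. Given that it is one, it is joined to $v$ with probability at most $(t-s)\sum_{e\in\partial S}T^A(v,e^+)$. By (K1), these sets contribute at most $\Delta(t-s)\chi^A(v)\,\mathbb ED(\mathcal C(s))\le C\eta\chi^A(v)$.

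This proves (11) with $C\eta$ in place of $\eta$, and with a number $\gamma=\gamma(f,\eta)$ in place of $\bar f$. Taking $A=\varnothing$ and $t\uparrow t_c$ shows that $|\gamma(f,\eta)-\gamma(f,\eta')|\le C(\eta+\eta')$. We take $\bar f$ to be the limit as $\eta\to0$. ∎

**Corollary 14.** *For every $\eta>0$ there is $C_\eta$ such that, for all $t<t_c$, $h>0$, finite $A$ and vertices $v$,*
$$\mathbb E\,\big|\Xi(\mathcal C^A_v)-\kappa m|\mathcal C^A_v|\big|\le h\chi\big(\eta\chi^A(v)+C_\eta(1+\Gamma(A))\big).$$

*Proof.* Only levels close to $t_c$ need to be considered. Let $f_t=\mathcal E/\chi$ and $f_{t,h}=\Xi/(h\chi)$, both at level $t$. Since $\mathbb Ef_t(\mathcal C)=\chi'/\chi$, (11) and Lemma 12 give $\bar f_t\to\kappa$ as $t\uparrow t_c$.

Computing $\overline\sum_{A,B}e(A,B)|A|(1-e^{-h|B|})$ by conditioning on either cluster gives
$$\mathbb E\,\Xi(\mathcal C)=\mathbb E\big[(1-e^{-h|\mathcal C|})\,\mathcal E(\mathcal C)/|\mathcal C|\big].$$
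By (11), the two sides are $h\chi^2\bar f_{t,h}+o(h\chi^2)$ and $\kappa m\chi+o(h\chi^2)$, uniformly in $h$. Thus $h\chi\bar f_{t,h}=\kappa m+o(h\chi)$. Apply (11) to $f_{t,h}$. ∎

### 6.3 The size of a subcritical cluster

*Proof of the second half of (2).* Let $a(t)=\mathbb E|\mathcal C|^2/\chi^3$, which is at most one by (4). By (K2), $\chi\le C\sqrt n+\mathbb E|\mathcal C|^2/n$. Taking $n$ to be a small multiple of $\chi^2$ shows that $\liminf a>0$.

Let $s<t<t_c$. For any three vertices of a $t$-cluster, there is an $s$-cluster $S$ from which they are reached by disjoint, possibly empty, paths outside $S$. Conditioning on $S$ and using the BK inequality gives
$$\mathbb E|\mathcal C(t)|^2\le\overline{\sum_S}\big(|S|+(t-s)\chi(t)f_t(S)\big)^3.$$
Apply (11) to $f_t$ at level $s$, and recall that $\bar f_t\to\kappa$. By Cauchy–Schwarz and (4),
$$\limsup_{t\uparrow t_c}\overline{\sum_S}\big|f_t(S)^3-\kappa^3|S|^3\big|=o(\chi(s)^3)\qquad\text{as }s\uparrow t_c.$$
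Hence $\limsup_{t\uparrow t_c}a(t)\le(\kappa(t_c-s)\chi(s))^3(a(s)+o(1))=a(s)+o(1)$. So $a$ has a positive limit, which we write as $\kappa^2\sigma^2$. ∎

Let $\phi_\delta(\mu,q)$ be the value of $\kappa m/\delta$ at level $t_c-\mu\delta$ with $h=q\delta^2$.

**Lemma 15.** *For $\mu,q>0$, as $\delta\to0$,*
$$\phi_\delta(\mu,q)\to\phi(\mu,q):=\sigma^{-2}\big(\sqrt{\mu^2+2\sigma^2q}-\mu\big).$$

*Proof.* We have $\partial_tm=\mathbb E[e^{-h|\mathcal C|}\Xi(\mathcal C)]$ and $\partial_hm=\mathbb E[|\mathcal C|e^{-h|\mathcal C|}]$. By Corollary 14,
$$\partial_\mu\phi_\delta+\phi_\delta\,\partial_q\phi_\delta\to0$$
locally uniformly on $(0,\infty)^2$. Also, $0\le\phi_\delta\le Cq/\mu$.

Fix $(\mu_0,q_0)$, and pass to a subsequence along which $\phi_\delta(\mu_0,q_0)\to\phi_0$. Follow the curve $q'(\mu)=\phi_\delta(\mu,q(\mu))$ from $(\mu_0,q_0)$ up to $\mu=K$. It stays in a compact set, so $\phi_\delta\to\phi_0$ along it, and $q(K)\to q_K=q_0+(K-\mu_0)\phi_0$.

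At $\mu=K$, expand $1-e^{-h|\mathcal C|}$ to second order. By (2) and (4),
$$\phi_0=\frac{q_K}K-\frac{\sigma^2q_K^2}{2K^3}+O\Big(\frac{q_K^3}{K^5}\Big).$$
Multiplying by $K$ and letting $K\to\infty$ gives $q_0=\mu_0\phi_0+\sigma^2\phi_0^2/2$. The only non-negative solution is $\phi(\mu_0,q_0)$. ∎

## 7 Encoding the invasion: Proof of Theorem 2

Let $\delta=N^{-1/2}$ and fix $\mu,q>0$. We use the exploration of Section 4.2 with $s=t_c-\mu\delta$ and $h=q\delta^2$. We write $\phi=\phi(\mu,q)$ and omit integer parts.

### 7.1 The running minimum at one subcritical level

**Lemma 16.** *For every $L\ge1$, $\max_{i:\,k_i\le LN}|\Lambda_i-\phi\,\delta I^s(k_i)|\to0$ in probability.*

*Proof.* By Lemma 15, $\kappa m/\delta\to\phi$. By Proposition 8, $\delta I^s(LN)\le\delta I^{t_c}(LN)+\mu L$ is tight. So it suffices to compare $\Lambda_i$ with
$$\kappa mI^s(k_i)=\int_s^\infty\kappa m|V^y|\,dy.$$

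Take $k=LN$ and $t=\infty$ in the definition of $\nu$. By (6), when $k_i\le LN$, both integrands in (8) differ from $\kappa m|V^y|$ by at most
$$\mathrm{Err}=\sum_{j\le\nu}\big|\Xi(B_j)-\kappa m|B_j|\big|+C_0h\chi\sum_{1\le j\le\nu}\langle1_{B_j},G1_{A_{j-1}}\rangle.$$
Sum Corollary 14 and (5), and use Lemma 7 and (10). With constants that may depend on $\mu$ and $L$,
$$\mathbb E\,\mathrm{Err}\le h\chi\,(C\eta N+C_\eta N^{19/20}).$$
As $h\chi=O(\delta)$, we get $\delta\,\mathbb E\,\mathrm{Err}\to0$. So for each fixed $K$, the levels $y\le t_c+K\delta$ contribute $o(1)$ to the difference, in probability.

At higher levels, all three integrands are at most $\Delta m\,g_y(LN)$. Fix $\zeta>0$. By Proposition 8, the event $\{W_{\zeta N}\le t_c+K\delta\}$ has probability close to one for large $K$, uniformly in $N$. On this event, the levels above $t_c+K\delta$ contribute at most $C\delta I^{t_c}(\zeta N)$. By Proposition 8 again, this is small in probability when $\zeta$ is small. ∎

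**Lemma 17.** *The process $(\delta I^s(Nz))_{z\ge0}$ converges in distribution, uniformly on compact sets, to $z\mapsto-\min_{z'\le z}(\sigma\mathsf B(z')-\mu z')$.*

*Proof.* For $\ell>0$, let $i(\ell)$ be the first $i$ with $\delta I^s(k_i)>\ell$, and put $S_N(\ell)=k_{i(\ell)}/N$. This is the inverse of the process under study.

Choose $L_N\to\infty$ with $L_N\le N$, and $\eta_N\to0$, such that the maximum in Lemma 16 with $L=L_N$ is at most $\eta_N$ with high probability. Let $\rho$ be the first $i$ for which either $k_i>L_NN$ or $|\Lambda_i-\phi\delta I^s(k_i)|>\eta_N$. Put $\iota(\ell)=i(\ell)\wedge\rho$. Then $\iota(\ell)+1$ is a bounded stopping time.

Up to time $\rho$, the increments of $\Lambda$ are at most $X^*=m\max_{i\le N^2}X_i$. As $m=O(\delta)$, we have $\mathbb Ee^{2X^*}\to1$. Moreover,
$$\Lambda_{\iota(\ell)}\le\phi\ell+\eta_N+X^*,$$
so $Z_{\iota(\ell)+1}$ is bounded in $L^2$. The last cluster is negligible, since $\mathbb E\,h|B_{\iota(\ell)+1}|\le h\chi\to0$.

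If $i(\ell)<\rho$, then also $\Lambda_{\iota(\ell)}\ge\phi\ell-\eta_N$. Otherwise, outside an event of vanishing probability, $k_\rho>L_NN$, and both terms in the next display are small. In either case,
$$Z_{\iota(\ell)+1}-e^{\phi\ell-qS_N(\ell)}\to0\quad\text{in }L^1.\tag{13}$$

By optional stopping, $\mathbb Ee^{-qS_N(\ell)}\to e^{-\phi\ell}$ for every $q>0$. Since $\phi(\mu,0+)=0$, the variables $S_N(\ell)$ are tight.

Now let $\ell_1<\dots<\ell_j<\ell'$, and let $H$ be a bounded continuous function of $S_N(\ell_1),\dots,S_N(\ell_j)$. On $\{i(\ell_j)<\rho\}$, the value of $H$ is known at time $\iota(\ell_j)+1$. On the complement, $\iota(\ell_j)=\iota(\ell')$. Hence
$$\mathbb E\big[H\,(Z_{\iota(\ell')+1}-Z_{\iota(\ell_j)+1})\big]=0.$$
By (13), any limit $S$ of the finite-dimensional distributions makes $e^{\phi(\mu,q)\ell-qS(\ell)}$ a martingale for every $q$. So $S$ has independent increments with Laplace exponent $\phi(\mu,\cdot)$. This is the law of the first passage times of $\sigma\mathsf B(z)-\mu z$ below $-\ell$.

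Inverting gives convergence of the finite-dimensional distributions in the lemma. The convergence is locally uniform because the processes are monotone and the limit is continuous. ∎

### 7.2 Recovering the walk

Let $\mu,L\ge1$ and $0<y\le s$. By Lemma 1, $k-g_y(k)$ is at most the size of the $y$-cluster of $u_k$. Run the exploration of Section 4.2 at level $y$, up to volume $LN$. By (4), Lemma 7 and (K1),
$$\mathbb E\max_{k\le LN}(k-g_y(k))\le\big(3\chi(y)^4\,\mathbb Ek_\nu\big)^{1/3}\le C(LN)^{1/3}(t_c-y)^{-4/3}.$$
Integrating over $y$ gives, with $C$ independent of $\mu$ and $N$,
$$\mathbb E\max_{k\le LN}\delta R^s(k)\le C(L/\mu)^{1/3}.$$

By (7),
$$\delta Y(Nz)=\big[\mu z-\delta I^s(Nz)\big]+\delta R^s(Nz).$$
By Lemma 17, the bracket converges in distribution to $\min_{z'\le z}(\sigma\mathsf B(z')+\mu(z-z'))$. As $\mu\to\infty$, this process tends to $\sigma\mathsf B$ almost surely, uniformly on $[0,L]$. The remaining term tends to zero in probability as $\mu\to\infty$, uniformly in $N$. This proves Theorem 2. ∎

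## 8 Above the critical point: Proofs of Theorems 3 and 4

### 8.1 Proof of Theorem 3

We use Groeneboom's description of the convex minorant of $\mathsf B$ [16]. The pairs (minus the slope, length) of its faces form a Poisson process with the intensity given in the theorem. Almost surely, $\mathsf B$ touches each face only at its two ends. Thus $\mathsf B(z)+\lambda z$ has exactly two minimisers if $-\lambda$ is the slope of a face, and one otherwise.

For $\lambda>0$, let $\mathsf g_N(\lambda)$ be the last $(t_c+\sigma\lambda\delta)$-cut divided by $N$, or $0$ if there is none. This is a non-increasing step function, and its jump locations and jump sizes are the points in the theorem. By Lemma 1(b), $\mathsf g_N(\lambda)$ is a global minimiser of the rescaled walk with drift $\sigma\lambda$. By Proposition 8(a), it is tight for each $\lambda$.

Pass to a subsequence and use Skorokhod's representation. We may assume that the rescaled walk converges almost surely to $\sigma\mathsf B$, and that $\mathsf g_N(1/j)$ converges for every integer $j\ge1$. Then, whenever $\lambda_N\to\lambda>0$, the sequence $\mathsf g_N(\lambda_N)$ is bounded, and its limit points minimise $\mathsf B(z)+\lambda z$.

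Near a value of $\lambda$ with one minimiser, the jumps of $\mathsf g_N$ therefore vanish. Near a value with two minimisers, $\mathsf g_N$ passes from one to the other with no intermediate limit point. It thus has exactly one non-vanishing jump there, whose size tends to the length of the face. This proves the convergence of the point process.

Finally, $W_k>t_c+\sigma\lambda\delta$ if and only if $N\mathsf g_N(\lambda)\ge k$. For fixed $\lambda$, the minimiser of $\mathsf B(z)+\lambda z$ is almost surely unique and has a continuous law. The first claim of the theorem follows. ∎

### 8.2 Proof of Theorem 4

We first extend Lemma 15 to all real $\mu$, by letting the parameter be complex as in Kesten [25].

Explore $\mathcal C$ edge by edge under percolation with parameter $p$ close to $p_c$. Let $\tau\le\Delta|\mathcal C|$ be the number of edges examined. Let $\zeta$ be a complex number with real part $p$. Let $\mathcal L_j$ be the product, over the first $j\wedge\tau$ edges, of $\zeta/p$ for an open edge and $(1-\zeta)/(1-p)$ for a closed one. This is a martingale of mean one, and
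$$|\mathcal L_j|\le\exp\big(C(\operatorname{Im}\zeta)^2j\big).$$

Consider
$$F(\zeta)=1-\mathbb E\big[\mathcal L_\tau e^{-h|\mathcal C|};\ \tau<\infty\big].$$
Expanded over finite explorations, this is a series of polynomials in $\zeta$ that does not depend on $p$. It converges uniformly for $|\operatorname{Im}\zeta|\le c\sqrt h$, so it is analytic there. On the real line it equals $m$.

Replace the constant $1$ by $\mathbb E\mathcal L_j$, where $j=\lceil1/h\rceil$, and treat the cases $\tau\le j$ and $\tau>j$ separately. By (K2),
$$|F(\zeta)|\le C\,\mathbb E\big[h|\mathcal C|\wedge1\big]\le C(\sqrt h+|p-p_c|).$$
So, for fixed $q$, the functions $\phi_\delta(\cdot,q)$ extend analytically to a strip around the real axis, and are locally bounded there as $\delta\to0$. By Montel's theorem and the identity theorem, Lemma 15 holds for every $\mu\in\mathbb R$.

Next, observe that
$$\phi(-\lambda,q)=\frac{2\lambda_+}{\sigma^2}+\int_0^\infty(1-e^{-qx})\frac{e^{-\lambda^2x/2\sigma^2}}{\sigma\sqrt{2\pi x^3}}\,dx.$$
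The continuity theorem for Laplace transforms and the monotonicity of tails give, for every $z>0$,
$$\frac\kappa\delta\,\mathbb P\big(|\mathcal C(t_c+\lambda\delta)|\ge z\delta^{-2}\big)\longrightarrow\frac{2\lambda_+}{\sigma^2}+\int_z^\infty\frac{e^{-\lambda^2x/2\sigma^2}}{\sigma\sqrt{2\pi x^3}}\,dx.\tag{14}$$

Take $\lambda=1$. By Proposition 8(b), the left side of (14) differs from $\kappa\,\theta(t_c+\delta)/\delta$ by at most $Cz^{-1/20}$. Letting $z\to\infty$ gives $\theta(t_c+\delta)\sim2\delta/(\kappa\sigma^2)$. Subtracting the contribution of infinite clusters from (14), with $z=1$, gives the second claim. ∎
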